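\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage{hyperref}

\title{K\"ahler Cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\IL}{\mathbb{L}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\omK}{\omega^{\mathrm K}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
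\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\begin{abstract}
We study the ring generated by compact K\"ahler manifolds subject to the double point relation. For projective manifolds this construction gives the Lazard ring. We prove that the K\"ahler ring is much larger: in every dimension at least eight, infinitely many K\"ahler manifolds are linearly independent modulo the projective ones, even after bimeromorphic manifolds are identified. Thus Chern numbers do not classify K\"ahler manifolds up to double point cobordism, and Kodaira's problem has a negative answer even up to cobordism.
\end{abstract}

\maketitle

\section{Introduction}

Stably complex manifolds are classified up to cobordism by their Chern numbers, and Quillen identified the resulting ring with the Lazard ring $\IL$ \cite{quillen}. The answer does not change when manifolds are replaced by far more rigid objects. Levine and Morel recovered $\IL$ from smooth projective varieties in characteristic zero \cite{lm}, and Levine and Pandharipande showed that a single relation suffices \cite{lp}. If a smooth variety $W_t$ degenerates to two smooth varieties $A$ and $B$ meeting transversally along $D$, one sets
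\begin{equation}
\label{eq:dp}
[W_t]=[A]+[B]-[\IP(N_{D/A}\oplus\sO_D)].
\end{equation}
Lowrey and Sch\"urg \cite{ls}, following Spivak's work on derived manifolds \cite{spivak}, proved that quasi-smooth derived schemes contribute no new classes. Annala obtained a version of their theorem in positive characteristic \cite{annala}. A proof that the derived cobordism ring of any finite-dimensional noetherian local ring is $\IL$ has recently been sketched in \cite{buchanan}, and the corresponding motivic statement over fields is proved in \cite{bh}.

Compact K\"ahler manifolds lie between projective varieties and stably complex manifolds, and relation \eqref{eq:dp} makes sense for them without change. It defines a graded ring $\omK_*$, which we call \emph{K\"ahler cobordism}, together with a homomorphism $\IL_*\to\omK_*$. Since the algebraic and the topological theory have the same coefficients, one might expect this homomorphism to be an isomorphism.

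Its surjectivity is a very weak form of Kodaira's problem, which asks whether every compact K\"ahler manifold deforms to a projective one. The answer to Kodaira's problem is positive up to dimension three \cite{kodaira,lin}. Voisin showed that it is negative from dimension four on \cite{voisin1}, and that it stays negative if bimeromorphic modifications are allowed \cite{voisin2}. Her obstructions lie in the cohomology ring. Cobordism allows much more: a manifold may be broken into pieces, the pieces may be deformed independently, and auxiliary manifolds may be added and later cancelled. For projective manifolds, these operations destroy all information except the Chern numbers.

We show that in the K\"ahler setting much more survives.

\medskip
\noindent{\bf Theorem \ref{thm:main}}\quad
{\sl For every $n\geq 8$ there is a surjective homomorphism
\[
\nu\colon\omK_n\longrightarrow\bigoplus_{j\geq 1}\IZ
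\]
which vanishes on all projective manifolds and takes equal values on bimeromorphic manifolds.}
\medskip

The same invariants give information about the multiplicative structure.

\medskip
\noindent{\bf Theorem \ref{thm:poly}}\quad
{\sl The quotient of $\omK_*$ by the ideal generated by the projective manifolds of positive dimension contains a polynomial ring on infinitely many generators of degree $8$.}
\medskip

The manifolds detected by $\nu$ are easy to describe. Let $S$ be a suitable non-algebraic two-dimensional torus with an endomorphism $\phi$, and let $P\to S$ be a suitable $\IP^1$-bundle that does not come from a holomorphic vector bundle. Pull $P$ back to $S\times S$ along the four maps
\[
z_1,\qquad z_2,\qquad z_1+z_2,\qquad z_1+\phi z_2,
\]
and take the fibre product. This is a K\"ahler manifold of dimension eight. We record in a \emph{rigid datum} $\tau$ the base torus and the second Stiefel--Whitney classes of the four bundles. A manifold is \emph{of type $\tau$} if it is generically such a fibre product. Our main technical result is that these manifolds can be neither created nor destroyed.

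\medskip
\noindent{\bf Theorem \ref{thm:conservation}}\quad
{\sl In a semistable degeneration of K\"ahler manifolds, the number of components of type $\tau$ is the same for all fibres.}
\medskip

Several ingredients come from earlier work. The use of four subtori to encode an endomorphism is due to Voisin \cite{voisin1}. So is the idea of recording rigidifying data in rational fibrations over the base, where bimeromorphic modifications cannot erase them \cite{voisin2}. Kresch observed that a $\IP^1$-bundle forces the square of an integral lift of its class $w_2$ to be congruent modulo $4$ to a Hodge class \cite{kresch}. We use this congruence twice: to exclude multisections, and to make rigidity a condition modulo $2$, so that it persists when the bundles acquire singularities. Keeping track of the birational types in a semistable fibre is the method of \cite{ns,kt}. The new step is the conservation theorem, in particular the extension of the Albanese map of one component to the whole degeneration.

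Our results concern the presentation \eqref{eq:dp}. We do not treat non-reduced special fibres, or analytic versions of the presentations in \cite{lm,ls}, and the dimensions $4\leq n\leq 7$ are left open.

Section \ref{sect:cob} defines $\omK_*$. In Section \ref{sect:type} we introduce manifolds of type $\tau$, show that no proper subvariety of such a manifold dominates the base torus, and construct examples. Section \ref{sect:alb} collects facts on Albanese maps in degenerations. The conservation theorem is proved in Section \ref{sect:cons}, and Section \ref{sect:ring} draws the consequences.

\subsection*{Notation}
Manifolds are complex. A subset is Zariski open if its complement is closed analytic. We write $\Delta$ for a disc with coordinate $t$, and $\Delta^*=\Delta\setminus\{0\}$. Given a map $Y\to M$ and a subset $U\subset M$, the preimage of $U$ is $Y_U$. The letter $F$ always stands for $(\IP^1)^k$. The cohomology of a torus is identified with the exterior algebra on $H^1$.

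An open subset $U$ of a connected manifold $M$ is \emph{large} if it is obtained from $M$ in finitely many steps, each of which removes a closed analytic subset of codimension at least two from the preceding open set. Then $U$ and $M$ have the same $\pi_1$ and the same $H^2$. Divisors, meromorphic functions, and sections of reflexive sheaves on $M$ extend from $U$ to $M$, by the theorems of Remmert--Stein, Levi and Hartogs. Removing an analytic subset of codimension at least three also leaves $H^4$ unchanged.

\section{K\"ahler cobordism}
\label{sect:cob}

We begin by fixing the class of families that give relations. A larger class makes our results stronger, so we do not require the total space to be K\"ahler.

\begin{defn}
\label{defn:deg}
A \emph{semistable degeneration of K\"ahler $n$-folds}, or simply a \emph{degeneration}, is a proper flat map $\pi\colon W\to\Delta$ from a manifold of pure dimension $n+1$ with the following properties.
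\begin{enumerate}[({D}1)]
\item Over $\Delta^*$, the map $\pi$ is a submersion with K\"ahler fibres.
\item The fibre $W_0$ is a reduced divisor with simple normal crossings.
\item Some class $\kappa\in H^2(W_0,\IR)$ restricts to a K\"ahler class on every irreducible component of $W_0$.
\end{enumerate}
It is a \emph{double point degeneration} if $W_0=A+B$ with $A$ and $B$ smooth. Here $A$, $B$ and $D=A\cap B$ may be disconnected or empty.
\end{defn}

\begin{exmp}
Every smooth proper family of K\"ahler manifolds over $\Delta$ is a double point degeneration with $B=\emptyset$. Condition (D3) holds whenever $W$ is K\"ahler.
\end{exmp}

Since the fibres are reduced, the finite part of the Stein factorization of $\pi$ is \'etale. A degeneration is therefore a disjoint union of degenerations with connected fibres.

\begin{defn}
The group $\omK_n$ is generated by the isomorphism classes of compact K\"ahler manifolds of pure dimension $n$. The relations are additivity for disjoint unions, and \eqref{eq:dp} for every double point degeneration and every $t\in\Delta^*$. Cartesian product makes $\omK_*=\bigoplus_n\omK_n$ a graded ring.
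\end{defn}

The algebraic double point relations hold in $\omK_*$, so \cite{lp} provides a ring homomorphism $\IL_*\to\omK_*$. Its image is spanned by the projective manifolds.

\begin{prop}
The map $\IL_n\to\omK_n$ is surjective for $n\leq 3$.
\end{prop}
\begin{proof}
A compact K\"ahler manifold of dimension at most three has arbitrarily small projective deformations \cite{kodaira,lin}. Small deformations of a K\"ahler manifold are K\"ahler, and two points of a connected complex space are joined by a chain of holomorphic discs.
\end{proof}

\begin{rem}
In the analytic category it matters whether the generators are smooth or derived. Let $L$ be a line bundle with $c_1(L)\neq 0$ on a torus without divisors. The derived vanishing locus of its zero section has class $c_1(L)$, which is not a combination of push-forwards of fundamental classes of compact complex manifolds. So the comparison theorem of \cite{ls} does not carry over to K\"ahler targets.
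\end{rem}

\section{Conic bundles over rigid tori}
\label{sect:type}

This section introduces the manifolds counted by our invariants and establishes their properties one manifold at a time.

\subsection{Background on $\IP^1$-bundles}

Let $P\to U$ be a holomorphic fibre bundle with fibre $\IP^1$. We write $w_2(P)\in H^2(U,\IZ/2)$ for the obstruction to lifting its structure group from $\PGL_2$ to $\SL_2$. The vertical vector fields form a rank three bundle $\fg(P)$ of Lie algebras, and $P$ is the conic of lines in $\fg(P)$ that are isotropic for the Killing form.

If $b\in H^2(U,\IZ)$ lifts $w_2(P)$, then $P$ is topologically the projectivization of a rank two bundle $V$ with $c_1(V)=b$. Hence
\begin{equation}
\label{eq:c2}
c_2(\fg(P))=4c_2(V)-b^2 .
\end{equation}
If $P$ has a section, with corresponding isotropic line bundle $L\subset\fg(P)$, then $w_2(P)$ is the reduction of $c_1(L)$.

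\begin{lem}
\label{lem:bundle}
Let $a\colon W\to M$ be a proper surjective map of connected manifolds.
\begin{enumerate}[(a)]
\item The set $\sU$ of regular values of $a$ with fibre isomorphic to $F$ is Zariski open, and $W_\sU\to\sU$ is a fibre bundle. It is a fibre product of $\IP^1$-bundles if $\pi_1(\sU)$ does not permute the factors of $F$.
\item Suppose that $W_U=P_1\times_U\dots\times_UP_k$ for $\IP^1$-bundles $P_i$ over a non-empty Zariski open set $U$. Then $\fg(P_i)$ and its Killing form extend to a reflexive sheaf $\fg_i$ on $M$ with a symmetric form. Over the locus where $\fg_i$ is locally free, the projection $W_U\to P_i\subset\IP(\fg_i)$ extends to a meromorphic map.
\end{enumerate}
\end{lem}
\begin{proof}
Let $T_{W/M}$ be the kernel of $da$.

(a) Consider the Zariski open set of regular values at which $R^qa_*T_{W/M}$ vanishes for all $q\geq 1$. By base change, it consists of the regular values whose fibre has a tangent bundle without higher cohomology. It therefore contains $\sU$, and $a$ is locally trivial over it. Since it is connected, it equals $\sU$ unless $\sU$ is empty. The last claim holds because the automorphism group of $F$ is $\PGL_2^k\rtimes\mathfrak S_k$.

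(b) The sheaf $\fg=a_*T_{W/M}$ is a torsion-free coherent sheaf of Lie algebras, and $\fg|_U=\bigoplus\fg(P_i)$. The endomorphisms of $\fg$ commuting with the adjoint action form a coherent sheaf. Over $U$ it has as a basis the projections $e_i$ onto the summands. Near any point of $M$, choose a section $c=\sum c_ie_i$ with pairwise distinct functions $c_i$. They are integral over $\sO_M$, hence locally bounded, and so they extend holomorphically across $M\setminus U$.

The coherent sheaf $\ker(c-c_i)$ consists of the sections of $\fg$ that lie in $\fg(P_i)$ over $U$. These kernels thus glue to a coherent sheaf of Lie algebras $\fg_i'$. We take for $\fg_i$ its double dual, with its Killing form. A point $w\in W_U$ projects to the line orthogonal to the kernel of $a^*\fg_i'\to T_W$ at $w$, so the projection is meromorphic.
\end{proof}

Let $T$ be a torus, $\beta\in H^2(T,\IZ/2)$, and $b$ an integral lift of $\beta$. Then $b^2$ is divisible by two, and the class
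\[
\xi(\beta)=b^2/2\ \bmod 2\ \in H^4(T,\IZ/2)
\]
does not depend on $b$. The next lemma is a form of Kresch's obstruction.

\begin{lem}
\label{lem:c2}
Let $M$ be a torus or a family of tori over $\Delta$. Let $P$ be a $\IP^1$-bundle over a large open subset of $M$ such that $\fg(P)$ extends to a reflexive sheaf $\fg$ on $M$. Then $c_2(\fg)=2x$, where $x\in H^4(M,\IZ)$ reduces to $\xi(w_2(P))$. The class $x$ is of type $(2,2)$ on the torus, or on every member of the family.
\end{lem}
\begin{proof}
The sheaf $\fg$ is locally free on a Zariski open set $M^\circ$ whose complement has codimension at least three. We define $c_2(\fg)$ in $H^4(M^\circ,\IZ)=H^4(M,\IZ)$. The Killing form extends to $\fg$. Its discriminant has no zeros on a large open set, hence none on $M^\circ$. So $P$ extends to a $\IP^1$-bundle over $M^\circ$, and \eqref{eq:c2} gives the first claim.

Let $T'$ be a member of the family, or $M$ itself, such that $T'\setminus M^\circ$ has codimension at least three in $T'$. Choose a smooth projective modification $\mu\colon T''\to T'$, an isomorphism over $M^\circ$, on which the pull-back of $\fg$ modulo torsion is a vector bundle $G$. The Hodge class $\mu_*c_2(G)$ agrees with $c_2(\fg)$ on $T'\cap M^\circ$, and so on $T'$. This covers all members outside a discrete subset of $\Delta$, and the others follow by continuity.
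\end{proof}

\subsection{Rigid data}

Endomorphisms of $H^1(T)$ act on $H^*(T)$ as derivations.

\begin{defn}
\label{defn:datum}
A \emph{rigid datum} $\tau=(T;\beta_1,\dots,\beta_k)$ consists of a torus $T$ and $k\geq 1$ classes $\beta_i\in H^2(T,\IZ/2)$ satisfying the following conditions.
\begin{enumerate}[({R}1)]
\item The N\'eron--Severi group $\NS(T)$ is zero.
\item The classes $\xi(\beta_i)$ are non-zero and pairwise distinct.
\item No non-zero endomorphism $N$ of $H^1(T,\overline{\IF}_2)$ with $N^2=0$ annihilates all the $\xi(\beta_i)$.
\end{enumerate}
\end{defn}

Fix a rigid datum, and put $g=\dim T$. By (R1), the torus $T$ contains no divisors, and neither do its large open subsets. So removing a proper closed analytic subset from a large open subset of $T$ leaves a large open subset. Condition (R1) is inherited by isogenous tori.

\begin{lem}
\label{lem:rigid}
Let $\sT\to\Delta$ be a family of tori with $\sT_0=T$. Suppose that each $\xi(\beta_i)$ lifts to a class $x_i\in H^4(\sT,\IZ)$ of type $(2,2)$ on every fibre. Then the period map of $\sT$ is constant.
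\end{lem}
\begin{proof}
The derivative of the period map at $t$ is a map $N\colon H^{1,0}(\sT_t)\to H^{0,1}(\sT_t)$. Extend it by zero on $H^{0,1}$, so that $N^2=0$. As $x_i$ stays in the second step of the Hodge filtration, $Nx_i$ lies in that step. But $Nx_i$ has type $(1,3)$, so it vanishes.

The equations $N^2=0$ and $Nx_i=0$ define a closed subscheme of a projective space over $\IZ$. Its fibre over the prime $2$ is empty by (R3). By properness it has no complex point, so $N=0$.
\end{proof}

\begin{prop}
\label{prop:nosub}
Let $U\subset T$ be large and let $I\subset\{1,\dots,k\}$ be non-empty. For $i\in I$, let $P_i\to U$ be a $\IP^1$-bundle with $w_2(P_i)=\beta_i$ such that $\fg(P_i)$ extends to a reflexive sheaf $\fg_i$ on $T$. Let $P_I$ be the fibre product of these bundles. Then no proper closed analytic subset $X\subset P_I$ maps onto $U$.
\end{prop}
\begin{proof}
Suppose that $X$ does. First let $I=\{i\}$. After shrinking $U$ to a smaller large set, $X\to U$ is finite \'etale, of degree $d\geq 1$.

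If $d=1$, then $X$ defines a line bundle $L\subset\fg_i|_U$. In a local meromorphic frame of $\fg_i$, the ratios of the coordinates of $L$ are meromorphic functions, and they extend across $T\setminus U$. Hence $L$ extends to a saturated subsheaf of $\fg_i$ of rank one, which is a line bundle on $T$. By (R1) we have $c_1(L)=0$. Then $\beta_i=0$, contrary to (R2).

If $d\geq 2$, choose an isogeny $T'\to T$ that splits $X$. Two disjoint sections decompose the pull-back of $\fg(P_i)$ into three line bundles. The decomposition extends to the pull-back of $\fg_i$ by reflexivity, and the summands are line bundles on $T'$. Since $\NS(T')=0$, we get $c_2(\fg_i)=0$. This contradicts Lemma \ref{lem:c2} and (R2).

Now let $I=J\sqcup\{i\}$ with $J\neq\emptyset$, and use induction. The image of $X$ in $P_J$ is all of $P_J$. The map $X\to P_J$ is finite \'etale outside a proper analytic subset, which does not map onto $U$. After shrinking $U$, it is finite \'etale everywhere. The fibres of $P_J\to U$ are simply connected, so every fibre of $X\to U$ is a disjoint union of graphs of maps $(\IP^1)^J\to\IP^1$.

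These maps cannot all be constant, since the image of $X$ in $P_i$ would then contradict the first case. The graph of a non-constant map meets every other graph, so $X$ is the graph of a map $P_J\to P_i$ over $U$ that is non-constant on fibres. On each fibre the pull-back of $c_1(\sO(1))$ has square zero, so the map factors through some $P_j$ with $j\in J$. By the first case, the ramification locus of $P_j\to P_i$ does not map onto $U$. Thus $P_j\cong P_i$ and $\beta_j=\beta_i$, contrary to (R2).
\end{proof}

\subsection{Manifolds of type $\tau$}

\begin{defn}
A compact connected manifold $Y$ is \emph{of type $\tau$} if there are a holomorphic map $f\colon Y\to T$, a non-empty Zariski open set $U\subset T$, and an isomorphism
\[
Y_U\cong P_1\times_U\dots\times_UP_k
\]
over $U$, where the $P_i$ are $\IP^1$-bundles with $w_2(P_i)=\beta_i$.
\end{defn}

Such a manifold has dimension $g+k$. The bundles $P_i$ and their Chern classes are allowed to vary.

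\begin{cor}
\label{cor:type}
Let $Y$ be of type $\tau$.
\begin{enumerate}[(a)]
\item The map $f$ is an isomorphism on $\pi_1$. If $Y$ is K\"ahler, it is an Albanese map.
\item The image in $T$ of any proper closed analytic subset of $Y$ has codimension at least two.
\item Every meromorphic $p$-form on $Y$ is the pull-back of a holomorphic $p$-form on $T$. In particular, all meromorphic functions on $Y$ are constant.
\item Every compact manifold bimeromorphic to $Y$ is of type $\tau$.
\item The manifold $Y$ is not a $\IP^1$-bundle with a section.
\end{enumerate}
\end{cor}
\begin{proof}
Part (a) holds because $\pi_1(Y_U)=\pi_1(T)$ surjects onto $\pi_1(Y)$. Part (b) follows from Lemma \ref{lem:bundle}(b) and Proposition \ref{prop:nosub}.

By (b), a meromorphic form is holomorphic on $Y_U$ after shrinking $U$. Since $F$ has no non-zero holomorphic forms of positive degree, the form descends to $U$, and it then extends to $T$. This proves (c).

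Let $Y'$ be bimeromorphic to $Y$. The meromorphic map from $Y'$ to the torus $T$ is holomorphic. By (b), after shrinking $U$ the map $Y_U\to Y'_U$ is an open embedding. It is also proper, hence an isomorphism. This proves (d).

Finally, $f$ is constant on rational curves. A section as in (e) would thus map onto $T$, contrary to (b).
\end{proof}

\subsection{Existence}

We first find the two-dimensional building block.

\begin{lem}
\label{lem:S}
For infinitely many pairwise non-isomorphic quartic fields $E$, there are a two-dimensional torus $S$, an endomorphism $\phi$ of $S$, and a $\IP^1$-bundle $P\to S$ with the following properties.
\begin{enumerate}[(a)]
\item The class $\xi(w_2(P))$ generates $H^4(S,\IZ/2)$.
\item The action of $\phi$ makes $H^1(S,\IF_2)$ a one-dimensional space over $\IF_2[\phi]=\IF_{16}$.
\item We have $\NS(S^m)=0$ for all $m$. The torus $S$ is simple, and $\End(S)\otimes\IQ=E$.
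\end{enumerate}
\end{lem}
\begin{proof}
Let $(S_0,\Theta)$ be a principally polarized abelian surface, so that $\Theta^2=2$. It carries a stable rank two bundle $V$ with determinant $\Theta$ \cite[Theorem 5.1.3]{hl}. The bundle $p\colon P_0=\IP(V)\to S_0$ satisfies (a). By Serre duality and stability,
\[
H^2(P_0,T_{P_0/S_0})=H^2(S_0,\fg(P_0))=H^0(S_0,\fg(P_0))^\vee=0 .
\]
So $H^q(T_{P_0})\to H^q(p^*T_{S_0})$ is surjective for $q=1$ and injective for $q=2$. Under these conditions, Horikawa's stability theorem \cite[Theorem 6.1]{horikawa} says that $p$ extends over every small deformation of $S_0$. Hence there is a non-empty open set $\mathcal J$ of linear complex structures on $\IR^4$ for which $\IR^4/\IZ^4$ carries a $\IP^1$-bundle satisfying (a).

Let $c$ be a positive odd integer, $\chi=x^4+x+c$ and $E=\IQ[x]/(\chi)$. The polynomial $\chi$ is irreducible modulo $2$ and has no real root. Its resolvent cubic $y^3-4cy-1$ is irreducible. Its discriminant $256c^3-27$ is congruent to $5$ modulo $8$, so it is not a square. The Galois group is therefore $\mathfrak S_4$. For every odd prime $\ell\equiv 2\bmod 3$ we can choose $c$ so that $\ell$ divides the discriminant exactly once. Then $\ell$ ramifies in $E$, so infinitely many fields occur.

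The companion matrix $C$ of $\chi$ commutes with a complex structure $J$ on $\IR^4$, because $E\otimes\IR\cong\IC^2$. The group $\GL_4(\IZ_{(2)})$ is dense in $\GL_4(\IR)$, so it contains an element $h$ with $hJh^{-1}\in\mathcal J$. Let $S$ be the corresponding torus, and let $\phi$ be an odd multiple of $hCh^{-1}$ with integer entries. Then (a) and (b) hold.

The group $E^\times$ acts on $H^*(S^m,\IQ)$ by automorphisms of Hodge structures. Its characters on $H^1$ are the four embeddings of $E$, and $H^{1,0}$ is the sum of the eigenspaces of two of them, say $\sigma_1$ and $\sigma_2$. Every character on $H^2$ is Galois conjugate to $\sigma_1^2$ or to $\sigma_1\sigma_2$, and the eigenspaces of these two have type $(2,0)$. The set of characters occurring in $\NS(S^m)\otimes\IC$ is Galois stable, so it is empty.

In particular $S$ contains no curve, so it is simple. Then $\End(S)\otimes\IQ$ is a division algebra acting on $\IQ^4$ and containing $E$, so it equals $E$.
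\end{proof}

\begin{prop}
\label{prop:exist}
Let $S$ be as in Lemma \ref{lem:S} and let $n\geq 8$. There are a rigid datum $\tau$ on a power of $S$ and a K\"ahler $n$-fold of type $\tau$. If one torus $S$ is fixed for each field $E$, then every finite product of these data is again a rigid datum.
\end{prop}
\begin{proof}
Write $n=2m+k$ with $m\geq 2$ and $m+2\leq k\leq m+4$. Put $T=S^m$, so that $H^1(T,\IF_2)=\IF_{16}^m$. Choose $k$ distinct $\IF_{16}$-lines $V_1,\dots,V_k$ in this space. We require that they include the $m$ coordinate axes and the lines spanned by
\[
(1,1,\dots,1)\qquad\text{and}\qquad(1,\phi,0,\dots,0).
\]
Lift a generator of $V_i$ to $\IZ[\phi]^m$. This gives a homomorphism $p_i\colon T\to S$ with $p_i^*H^1(S,\IF_2)=V_i$. Put $\beta_i=p_i^*w_2(P)$.

The class $\xi(\beta_i)$ generates $\bigwedge^4V_i$, so (R2) holds. Condition (R1) is Lemma \ref{lem:S}(c). For (R3), extend scalars to $\overline\IF_2$. An endomorphism $N$ that annihilates $\bigwedge^4V_i$ preserves $V_i$. Because of the coordinate axes, $N$ is block diagonal. The line $(1,\dots,1)$ forces the blocks to be equal, and the line $(1,\phi,0,\dots,0)$ forces them to commute with $\phi$. Hence $N$ lies in $\IF_{16}\otimes\overline\IF_2$, which has no non-zero nilpotents.

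The manifold
\[
Y=p_1^*P\times_T\dots\times_Tp_k^*P
\]
is of type $\tau$. It is K\"ahler because its anticanonical bundle is relatively ample over $T$.

The product of several data consists of the product torus and the pull-backs of all the classes $\beta_i$. Condition (R2) is clear. An endomorphism as in (R3) preserves all the spaces $V_i$, hence the $H^1$ of each factor, and so it vanishes. If $S$ and $S'$ belong to non-isomorphic fields, there is no non-zero homomorphism from $S$ to the dual of $S'$. Together with Lemma \ref{lem:S}(c), this gives (R1).
\end{proof}

\section{Albanese maps of degenerations}
\label{sect:alb}

Throughout this section, $\pi\colon W\to\Delta$ is a degeneration with connected fibres, and the $A_i$ are the components of $W_0$. We need criteria for the Albanese maps of the smooth fibres to extend to $W$.

Recall from \cite{clemens} that $W$ deformation retracts onto $W_0$. The retraction can be chosen so that the fibre of $W_t\to W_0$ over a point lying on $r$ components is $(S^1)^{r-1}$. The first homology of these fibres is generated by the \emph{vanishing circles}, which are the fibres for $r=2$.

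The map $\pi$ is a submersion along the smooth locus of $W_0$. So a compact cycle in that locus can be \emph{pushed} to a continuous family of cycles in the fibres $W_t$, parametrized by a small disc around $0$. The homology class of a pushed cycle is invariant under monodromy. A vanishing circle is homologous to the push of a small loop in $A_i$ around $A_i\cap A_j$.

\begin{lem}
\label{lem:H1}
Let $t\neq 0$, and take coefficients in $\IZ$, $\IR$ or $\IC$. The map $H^1(W)\to H^1(W_t)$ is injective, and its image consists of the classes that are zero on the vanishing circles. If the monodromy on $H^1(W_t)$ is trivial, the map is bijective.
\end{lem}
\begin{proof}
The first claim follows from the Leray sequence of $W_t\to W_0$. It then suffices to prove the second with real coefficients.

If the monodromy is trivial, a class on $W_t$ lifts to some $u\in H^1(W\setminus W_0,\IR)$. Its residues $r_i$ along the $A_i$ satisfy $\sum r_i[A_i]=0$ in $H^2(W,\IR)$. We also have $\sum[A_i]=0$. Restricting to $A_j$ and multiplying by $\kappa^{n-1}$, we find
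\[
\sum_{i\neq j}(r_i-r_j)\int_{A_i\cap A_j}\kappa^{n-1}=0 .
\]
Apply this to an index $j$ with $r_j$ maximal. Since $W_0$ is connected, all the $r_i$ are equal. After subtracting a class pulled back from $\Delta^*$, the class $u$ has no residues, and so it extends to $W$.
\end{proof}

All fibres satisfy $H^0(W_t,\sO)=\IC$, so $R^1\pi_*\sO_W$ is torsion-free. Its fibre at $t$ injects into $H^1(W_t,\sO)$, and its space of global sections is $H^1(W,\sO)$.

\begin{lem}
\label{lem:alb}
Suppose that the monodromy on $H^1(W_t)$ is trivial, and let $H=H^1(W,\IZ)$. There is a subbundle $\sF\subset H\otimes\sO_\Delta$ such that $\sF_t=H^{1,0}(W_t)$ for $t\neq 0$, and such that $\sF_0$ restricts to classes of type $(1,0)$ on each $A_i$. If $\sF_0\cap\overline{\sF}_0=0$, then $(H,\sF)$ defines a family of tori $\sT\to\Delta$, and there is a holomorphic map $a\colon W\to\sT$ over $\Delta$ inducing the identity on $H$.
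\end{lem}
\begin{proof}
Let $\sF$ be the kernel of $H\otimes\sO_\Delta\to R^1\pi_*\sO_W$. It is a subbundle because the target is torsion-free, and its rank is $h^{1,0}(W_t)$. For each $t$, the fibre $\sF_t$ maps to zero in $H^1(W_t,\sO)$. This gives the first claim.

A section of $\sF$ is a homomorphism $u\colon\pi_1(W)\to\sO(\Delta)$ whose class in $H^1(W,\sO)$ vanishes. So there is a holomorphic function $z$ on the universal cover of $W$ with $z(\lambda w)=z(w)+u(\lambda)(\pi(w))$ for all $\lambda\in\pi_1(W)$. The functions obtained from a frame of $\sF$ define $a$.
\end{proof}

\begin{lem}
\label{lem:const}
Suppose that $W_t$ has Albanese torus isomorphic to $T$ for all $t$ in a non-empty open subset of $\Delta^*$. Then there is a holomorphic map $a\colon W\to T\times\Delta$ over $\Delta$ that restricts to a given Albanese map on a given fibre in that subset.
\end{lem}
\begin{proof}
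Only countably many points of the period domain give a torus isomorphic to $T$. So the period map on the universal cover of $\Delta^*$ is constant. The monodromy $\mu$ is thus an automorphism of the Hodge structure $H^1(W_t)$, and the image of $\mu-1$ is a Hodge substructure.

Let $u$ be a class of type $(1,0)$ in this image. It vanishes on all pushed loops. By Lemma \ref{lem:H1} it extends to $W$, and the extension is zero on every $A_i$. Its image in $R^1\pi_*\sO_W$ vanishes over $\Delta^*$, and hence everywhere. So $u$ is represented by a closed holomorphic form on $W$. This form is exact on each $A_i$, and therefore zero there. All its periods on $W_0$ vanish, so $u=0$.

It follows that $\mu=1$. Now apply Lemma \ref{lem:alb}, in which $\sF$ is constant.
\end{proof}

\section{The conservation theorem}
\label{sect:cons}

Fix a rigid datum $\tau=(T;\beta_1,\dots,\beta_k)$, and let $\pi\colon W\to\Delta$ be a degeneration with connected fibres. We first pass from the special fibre to the general one, and then in the opposite direction.

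\subsection{From the special fibre to the general fibre}

The difficulty is to extend the Albanese map of a component $A$ to $W$. The double locus may map onto subtori of positive dimension, so one-forms on $A$ cannot simply be extended by zero. We extend forms of degrees $g-1$ and $g$ instead, and recover the one-forms by division.

Write $\Omega^p_\pi=\Omega^p_{W/\Delta}(\log W_0)$. Since the components of $W_0$ are K\"ahler, Steenbrink's theory applies \cite{steenbrink}, \cite[Section 11.2]{ps}. It says that the hypercohomology of $\Omega^\bullet_\pi|_{W_0}$ has the same dimensions as the cohomology of $W_t$, and that its Hodge spectral sequence degenerates at $E_1$. By semicontinuity, the numbers $h^q(W_t,\Omega^p_\pi|_{W_t})$ are then constant on $\Delta$. By Grauert's theorem, the restriction map
\begin{equation}
\label{eq:ext}
H^0(W,\Omega^p_\pi)\longrightarrow H^0(W_0,\Omega^p_\pi|_{W_0})
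\end{equation}
is surjective.

Let $A$ be a component of $W_0$ of type $\tau$, with its map $f\colon A\to T$, and let $D$ be its intersection with the other components. By Corollary \ref{cor:type}(b), we may choose the Zariski open set $U\subset T$ so that $A_U\cap D=\emptyset$. Let $\gamma_1,\dots,\gamma_g$ be a basis of $f^*H^0(T,\Omega^1)$.

\begin{lem}
\label{lem:theta}
There are a holomorphic section $\Phi$ of $\Omega^g_\pi$ and meromorphic sections $\theta_1,\dots,\theta_g$ of $\Omega^1_\pi$ on $W$ with the following properties.
\begin{enumerate}[(a)]
\item The section $\Phi$ restricts to $\gamma_1\wedge\dots\wedge\gamma_g$ on $A$ and to zero on the other components of $W_0$. Each $\theta_i$ is holomorphic near $A_U$ and restricts to $\gamma_i$ on $A_U$.
\item Near $W_0$, every meromorphic section of $\Omega^p_\pi$ on $W$ has the form $\sum_Ic_I(t)\theta_I$. Here the $\theta_I$ are the $p$-fold wedge products of the $\theta_i$, and the $c_I$ are meromorphic germs at $0$.
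\item The $\theta_i$ are closed along the fibres of $\pi$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Put $\gamma=\gamma_1\wedge\dots\wedge\gamma_g$. Let $\hat\gamma_j\in f^*H^0(T,\Omega^{g-1})$ be defined by $\gamma_i\wedge\hat\gamma_j=\delta_{ij}\gamma$. Since $\dim f(D)\leq g-2$, the forms $\gamma$ and $\hat\gamma_j$ pull back to zero on the components of $D$. They are therefore sections of $\Omega^\bullet_A(\log D)(-D)$. This is the subsheaf of $\Omega^\bullet_\pi|_{W_0}$ of sections vanishing on the other components. By \eqref{eq:ext} they extend to sections $\Phi$ and $\Psi_j$ on $W$.

A fibre $F$ of $A_U\to U$ has trivial normal bundle in $W$, and $H^1(F,\sO)=H^1(F,T_F)=0$. By \cite{kodaira2}, its deformations in $W$ are unobstructed. They fill out a neighbourhood $B\times\Delta'\times F$, where $B$ is a ball of dimension $g$ and $\pi$ is the projection to $\Delta'\subset\Delta$. There $\Phi$ and the $\Psi_j$ are pulled back from $B\times\Delta'$. If the neighbourhood is small, they are frames for the relative forms of degrees $g$ and $g-1$ on $B\times\Delta'$. So the linear equations
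\[
\theta_i\wedge\Phi=0,\qquad\theta_i\wedge\Psi_j=\delta_{ij}\Phi
\]
have a unique solution at each point of the neighbourhood. Their coefficients are holomorphic on the connected manifold $W$. By the identity theorem and Cramer's rule, the solution extends to a meromorphic section on $W$.

(b) Let $\eta$ be a meromorphic section. After multiplying by a power of $t$, we may assume that it has no pole along $A$. By Corollary \ref{cor:type}(c), we have $\eta|_A=\sum c_{I,0}\gamma_I$ with constants $c_{I,0}$. Then $(\eta-\sum c_{I,0}\theta_I)/t$ has no pole along $A$, and we can repeat the argument.

Choose a point of $A_U$ at which $\eta$ is holomorphic, and complete the $\theta_I$ to a frame there. We have shown that the Taylor series of the coefficient of $\theta_I$ in $\eta$ involves only $t$, and that the remaining coefficients have Taylor series zero. This proves the formula near that point. It holds near $W_0$ by the identity theorem.

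(c) Suppose that the relative differential $d\theta_i$ is non-zero. By (b), for some integer $m$ we have $t^md\theta_i=\sum c_I(t)\theta_I$, where the $c_I$ are holomorphic and not all zero at $0$. The map $H^2(T,\IC)\to H^2(A_U,\IC)$ is injective. So $\sum c_I(0)\gamma_I$ has a non-zero integral over some two-cycle in $A_U$. Push this cycle to $W_t$. For small $t\neq 0$, the integral of $t^md\theta_i$ over it is zero by Stokes' theorem. Letting $t$ tend to $0$ gives a contradiction.
\end{proof}

\begin{lem}
\label{lem:q}
The monodromy on $H^1(W_t)$ is trivial, and $H^1(W,\IQ)\to H^1(A,\IQ)$ is an isomorphism.
\end{lem}
\begin{proof}
Shrink $\Delta$ so that the poles of the $\theta_i$ lie in $W_0\cup Z$, where $Z$ is a reduced divisor with no component in a fibre. By Lemma \ref{lem:theta}(b), the sheaf $\pi_*(\Omega^1_\pi(Z))$ has rank at most $g$. For general $t$ we thus have
\[
h^0(W_t,\Omega^1(Z_t))\leq g .
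\]
Fix such a $t$, small. Put $q=h^{1,0}(W_t)$, and let $\rho$ be the dimension of the space of homologically trivial $\IC$-divisors supported on $Z_t$. The residue sequence gives
\[
b_1(W_t\setminus Z_t)=2q+\rho .
\]

The obstruction to realizing a $\IC$-divisor as the residue of a logarithmic one-form is its class in $H^1(W_t,\Omega^1)$. As $W_t$ is K\"ahler, this vanishes for homologically trivial divisors. Counting these logarithmic forms together with the holomorphic ones, we obtain
\[
q+\rho\leq g .
\]

On the other hand, choose $2g$ loops in $A_U$ that form a basis of $H_1(T,\IZ)$, and push them to $W_t\setminus Z_t$. The period matrix of the closed forms $\theta_i$ and $\bar\theta_i$ on these loops is close to that of the $\gamma_i$ and $\bar\gamma_i$, so it is invertible. The pushed loops are therefore linearly independent, and
\[
2g\leq 2q+\rho .
\]

The two inequalities force $q=g$ and $\rho=0$. So the pushed loops form a basis of $H_1(W_t,\IQ)$. The monodromy is thus trivial, and Lemma \ref{lem:H1} gives the second claim.
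\end{proof}

\begin{prop}
\label{prop:open}
If $W_0$ has a component of type $\tau$, then it has exactly one, and $W_t$ is of type $\tau$ for all small $t\neq 0$.
\end{prop}
\begin{proof}
We keep the notation above. Lemmas \ref{lem:q} and \ref{lem:alb} give a map $a\colon W\to\sT$ to a family of tori. Its restriction to $A$ is, up to translation, the composite of $f$ with an isogeny $h\colon T\to\sT_0$.

Pull back a nowhere vanishing relative $g$-form from $\sT$. By Lemma \ref{lem:theta}(a) and (b), the result is $c(t)\Phi$ with $c$ holomorphic at $0$. It vanishes on the components of $W_0$ other than $A$, so none of them maps onto $\sT_0$. A second component of type $\tau$ would map onto $\sT_0$, by Lemma \ref{lem:q} applied to it. This proves uniqueness.

It also follows that a general point of $\sT_0$ is a regular value of $a$, with fibre a disjoint union of $\deg h$ copies of $F$. The set of critical values meets $\sT_0$ in codimension at least two. After shrinking $\Delta$, it meets every fibre in codimension at least two. By purity of the branch locus, the finite part of the Stein factorization of $a$ is \'etale. Since $a$ is surjective on $\pi_1$, its fibres are connected. So $h$ is an isomorphism, and we identify $\sT_0$ with $T$.

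The set $\sU\subset\sT$ of Lemma \ref{lem:bundle}(a) meets $\sT_0$. After shrinking $\Delta$ again, its complement has codimension at least two in every fibre. Then $\sU$ and $\sU\cap\sT_0$ have the same $\pi_1$ and the same $H^2$. Hence $W_\sU$ is a fibre product of $\IP^1$-bundles $\sP_i$ with $w_2(\sP_i)=\beta_i$.

By Lemmas \ref{lem:bundle}(b) and \ref{lem:c2}, each $\xi(\beta_i)$ lifts to a class of type $(2,2)$ on all fibres of $\sT$. Lemma \ref{lem:rigid} now gives $\sT=T\times\Delta$. The maps $W_t\to T$ exhibit the fibres $W_t$ as manifolds of type $\tau$.
\end{proof}

\subsection{From the general fibre to the special fibre}

Here the map to the torus is provided by Lemma \ref{lem:const}. What has to be shown is that its fibres do not degenerate over a general point of $T\times\{0\}$.

\begin{prop}
\label{prop:closed}
If $W_t$ is of type $\tau$ for all $t$ in a non-empty open subset of $\Delta^*$, then $W_0$ has a component of type $\tau$.
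\end{prop}
\begin{proof}
Lemma \ref{lem:const} gives a map $a\colon W\to M=T\times\Delta$ that restricts on one fibre to the map $f$ defining its type. Let $\sU\subset M$ be the non-empty set of Lemma \ref{lem:bundle}(a). Let $\Sigma$ be the discrete set of those $t$ for which $\sU$ misses $T\times\{t\}$. Since $T$ has no divisors, the complement of $\sU$ has codimension at least two in all other fibres. In particular $\sU$ is large in $T\times(\Delta\setminus\Sigma)$.

The group $\pi_1(T)$ does not permute the factors of $F$. For $t\notin\Sigma$ we thus have $k$ bundles over $\sU\cap(T\times\{t\})$. Their classes $w_2$ are locally constant in $t$, so they are $\beta_1,\dots,\beta_k$. These are distinct, so $\pi_1(\Delta\setminus\Sigma)$ does not permute the factors either. Hence
\[
W_\sU=\sP_1\times_\sU\dots\times_\sU\sP_k ,
\]
where $\sP_i$ has class $\beta_i$ over each $t\notin\Sigma$. If $0\notin\Sigma$, the component of $W_0$ that meets $W_\sU$ is of type $\tau$, and we are done. We therefore assume, after shrinking $\Delta$, that $\Sigma=\{0\}$, and derive a contradiction. Write $T_0=T\times\{0\}$.

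We first extend each $\sP_i$ across a general point of $T_0$. By Lemma \ref{lem:bundle}(b), $\fg(\sP_i)$ extends to a reflexive sheaf $\sE$ on $M$ with a symmetric form $Q$. The induced map $\sE\to\sE^\vee$ is an isomorphism away from $T_0$, by reflexivity. We regard both sheaves as subsheaves of $\sE[t^{-1}]$.

Let $j\geq 0$ be minimal with $t^j\sE^\vee\subset\sE$. If $j\geq 2$, then $Q$ is still holomorphic on $\sE+t^{j-1}\sE^\vee$, and replacing $\sE$ by the reflexive hull of this sheaf lowers $j$. So we may assume that
\[
t\sE^\vee\subset\sE\subset\sE^\vee .
\]
Along a non-empty Zariski open subset of $T_0$, the sheaf $\sE$ is locally free and $\sE^\vee/\sE$ is a vector bundle on $T_0$, of rank $r$ say. Near such points $Q$ can be diagonalized, with $3-r$ entries equal to $1$ and $r$ entries equal to $t$.

Make the base change $t=s^2$, and let $\sE'$ be the reflexive hull of $\sE+s\sE^\vee$. The form $Q$ is non-degenerate on $\sE'$ at the points just considered. Its conic is thus a $\IP^1$-bundle over a large Zariski open set that meets $s=0$. Let $P$ be the restriction of this bundle to $s=0$. Then $w_2(P)=\beta_i$, and $\fg(P)=\bigwedge^2\sE'|_{s=0}$ extends to a reflexive sheaf on $T$.

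The images of $\sE$ and $s\sE^\vee$ in $\sE'|_{s=0}$ have ranks $3-r$ and $r$. If one of them had rank two, it would cut out a bisection of $P$, contrary to Proposition \ref{prop:nosub}. So $r=0$ or $r=3$. Returning to the original disc, either $Q$ or $Q/t$ is non-degenerate on $\sE$ at a general point of $T_0$. This gives the required extension of $\sP_i$.

We obtain a Zariski open set $\sU'\subset\sU\cup T_0$ that meets $T_0$ and over which all the $\sP_i$ extend. Let $W'\to\sU'$ be the fibre product of the extensions. By Lemma \ref{lem:bundle}(b), the identification away from $t=0$ extends to a bimeromorphic map
\[
\psi\colon W'\dashrightarrow W_{\sU'}
\]
over $\sU'$, after shrinking $\sU'$ if necessary. Its indeterminacy locus has codimension at least two, so it is a proper analytic subset of $W'_0$. By Proposition \ref{prop:nosub} it does not map onto $\sU'\cap T_0$. Remove its image from $\sU'$.

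Now $\psi$ is a proper modification of manifolds. Its exceptional set is a divisor contained in the irreducible divisor $W'_0$. But $\psi$ maps $W'_0$ onto the divisor $W_0\cap W_{\sU'}$, so the exceptional set is empty. Thus $\psi$ is an isomorphism and $\sU$ meets $T_0$, contrary to our assumption.
\end{proof}

We can now combine the two directions. For a compact reduced space $X$ with smooth irreducible components, let $\nu_\tau(X)$ be the number of its irreducible components of type $\tau$.

\begin{thm}[Conservation]
\label{thm:conservation}
Let $\tau$ be a rigid datum and let $W\to\Delta$ be a semistable degeneration of K\"ahler manifolds. Then $\nu_\tau(W_t)=\nu_\tau(W_0)$ for all $t\in\Delta$.
\end{thm}
\begin{proof}
We may assume that the fibres are connected. Let $O$ be the set of $t\in\Delta^*$ for which $W_t$ is of type $\tau$. The restriction of $W$ to a small disc around any point of $\Delta^*$ is again a degeneration. So $O$ is open by Proposition \ref{prop:open}, and it is then closed in $\Delta^*$ by Proposition \ref{prop:closed}.

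If $O$ is empty, Proposition \ref{prop:open} gives $\nu_\tau(W_0)=0$. Otherwise $O=\Delta^*$. Then $W_0$ has a component of type $\tau$ by Proposition \ref{prop:closed}, and only one by Proposition \ref{prop:open}.
\end{proof}

\section{The K\"ahler cobordism ring}
\label{sect:ring}

It remains to read the conservation theorem as a statement about $\omK_*$.

\begin{cor}
\label{cor:nu}
For every rigid datum $\tau$, the count $\nu_\tau$ defines a homomorphism of groups $\omK_*\to\IZ$. It takes equal values on bimeromorphic manifolds, and it vanishes on every connected manifold that has a non-constant meromorphic function.
\end{cor}
\begin{proof}
In a double point degeneration, Theorem \ref{thm:conservation} gives $\nu_\tau(W_t)=\nu_\tau(A)+\nu_\tau(B)$. The last term of \eqref{eq:dp} is a $\IP^1$-bundle with a section, so $\nu_\tau$ vanishes on it by Corollary \ref{cor:type}(e). The other claims are Corollary \ref{cor:type}(d) and (c).
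\end{proof}

Fix tori $S_1,S_2,\dots$ as in Lemma \ref{lem:S}, belonging to pairwise non-isomorphic fields. They are simple and pairwise non-isogenous.

\begin{thm}
\label{thm:main}
For every $n\geq 8$ there is a surjective homomorphism
\[
\nu\colon\omK_n\longrightarrow\bigoplus_{j\geq 1}\IZ
\]
which vanishes on all projective manifolds and takes equal values on bimeromorphic manifolds.
\end{thm}
\begin{proof}
Proposition \ref{prop:exist} gives a rigid datum $\tau_j$ on a power of $S_j$ and a K\"ahler $n$-fold $Y_j$ of type $\tau_j$. The Albanese torus of a K\"ahler manifold of type $\tau_j$ is a power of $S_j$, so a connected K\"ahler manifold has at most one of these types. Hence $\nu=(\nu_{\tau_j})_j$ takes values in the direct sum, and it sends $[Y_j]$ to the $j$-th basis vector. The other properties follow from Corollary \ref{cor:nu}.
\end{proof}

\begin{cor}
For every $n\geq 8$ there are two compact K\"ahler $n$-folds, possibly disconnected, which have the same Chern numbers and whose classes in $\omK_n\otimes\IQ$ differ.
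\end{cor}
\begin{proof}
Complex cobordism is generated as a group by projective manifolds. So there are projective manifolds $X$ and $X'$ such that $Y_1\sqcup X$ and $X'$ have the same Chern numbers. The homomorphism $\nu_{\tau_1}$ takes the values $1$ and $0$ on them.
\end{proof}

\begin{thm}
\label{thm:poly}
The quotient of $\omK_*$ by the ideal generated by the projective manifolds of positive dimension contains a polynomial ring on infinitely many generators of degree $8$.
\end{thm}
\begin{proof}
Take the manifolds $Y_j$ above for $n=8$. A non-constant monomial in the $Y_j$ is of type $\tau$, where $\tau$ is the corresponding product of the $\tau_j$. This datum is rigid by Proposition \ref{prop:exist}. Different monomials have non-isogenous Albanese tori, so $\nu_\tau$ takes the value $1$ on the given monomial and $0$ on all others.

The ideal in question is spanned by connected manifolds with a projective factor of positive dimension, so $\nu_\tau$ vanishes on it by Corollary \ref{cor:nu}. The monomials are therefore linearly independent in the quotient.
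\end{proof}

\end{document}
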